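# Galois Groups of Étale Coverings of the $p$-adic Projective Line

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$, and $X$ the projective line over $C$, regarded as a Berkovich space. This space is contractible and has no non-trivial finite étale covering. Nevertheless, the period map of Gross and Hopkins [GH94] makes the open unit disc an étale covering space of $X$ of infinite degree. De Jong [dJ95] introduced the topological group $\Pi$ that classifies such coverings, and deduced that $\Pi$ maps continuously to $\mathrm{SL}(2,\mathbb Q_p)$ with dense image.

Little is known about $\Pi$ beyond this. To our knowledge, all the coverings of $X$ constructed so far come from $p$-adic period maps (cf. [RZ96], [SW20]). Howe [How25a], [How25b] recently used such examples to show that $\Pi$ depends on $C$ and need not be topologically countably generated. For larger categories of coverings, see [ALY23].

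Call a locally compact group $M$ a *Galois group over $X$* if there is a continuous homomorphism $\Pi\to M$ with dense image. This paper concerns the inverse Galois problem for $X$, the counterpart of Abhyankar's problem for the affine line in characteristic $p$ [Ray94]:

**Question.** *Which closed subgroups of $\mathrm{GL}(n,F)$, for $F$ a local field, are Galois groups over $X$? In other words, what are the monodromy groups of local systems on $X$? And are there Galois groups over $X$ that are not linear?*

We answer the first part completely (Theorem 4.2):

*A closed subgroup $M\neq1$ of $\mathrm{GL}(n,F)$ is a Galois group over $X$ if and only if $F$ is a finite extension of $\mathbb Q_p$ and $M$ has no proper open normal subgroup.*

We also describe these groups explicitly. They include all simply connected isotropic almost simple $p$-adic groups, even those such as $E_8(\mathbb Q_p)$ that have no non-trivial minuscule cocharacter and hence no local Shimura tower. On the other hand, every local system on $X$ with coefficients in $\mathbb Q_\ell$ ($\ell\ne p$) or in $\mathbb F_q((t))$ is trivial.

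The second part has an affirmative answer (Theorem 5.2). For every $p$ we construct étale coverings of $X$ by the open unit disc whose Galois groups are simple and have no non-trivial linear representation. For odd $p$ these are the universal groups $U(\mathrm{Alt}(d))^+$ of Burger and Mozes. We do not classify the non-linear Galois groups.

The restrictions come from a maximum principle in the spirit of the Ahlfors–Schwarz lemma. It shows that the radii of the discs over which an infinite covering splits must decay exponentially along some sequence of sheets. The function to which we apply it is a variant of the different function of Cohen, Temkin and Trushin [CTT16]. For $\ell$-adic coefficients the vanishing is also suggested by the conductor theory of Huber [Hub01] and Ramero [Ram05], though we have not found it stated. That theory relies on finiteness of wild monodromy, which fails for coefficients of characteristic $p$.

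The paper is arranged as follows. In §2 we recall the facts we need on coverings and analytic curves. In §3 we prove the decay of splitting radii. The classification is proved in §4, and §5 gives examples, including the non-linear ones.

*Notation and conventions.* We write $k$ for the residue field of $C$, $z$ for the coordinate on $X$, and $o$ for the Gauss point. The base point of $\Pi$ is $x_0=\{z=0\}$. A local field is a non-discrete locally compact field. Analytic spaces are Berkovich spaces, except in 4.4–4.8, where $X$ is viewed as an adic space.

## 2. Coverings and skeleta

The material of this section is known.

**2.1.** *The fundamental group.* A morphism $f\colon Y\to X$ is an *étale covering* if every point of $X$ has an open neighbourhood over which $Y$ is a disjoint union of finite étale coverings. The group $\Pi$ is the automorphism group of the fibre functor at $x_0$. The stabilizers of points in the fibres form a basis of open subgroups.

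By [dJ95, Theorems 2.9, 2.10], the fibre functors at any two geometric points are isomorphic; such an isomorphism is called a *path*. Moreover, connected coverings correspond to transitive continuous discrete $\Pi$-sets. The same holds for any connected space in place of $X$.

A connected étale covering of $X$ of finite degree is algebraic, hence an isomorphism.

**2.2.** *Skeleta.* Let $Y$ be a connected smooth separated curve. A *skeleton* of $Y$ is the locally finite metric graph $\Sigma\subset Y$ attached to a triangulation by points of type 2. Skeleta exist, and the vertex set can be taken to contain any given closed discrete set of points of type 2 ([Duc, 5.1.14]). The components of $Y-\Sigma$ are open discs, each attached to one point of type 2 of $\Sigma$, and every such point has discs attached to it.

For a continuous piecewise affine function $u$ on $\Sigma$, let $\Delta u$ be the measure whose mass at $y$ is the sum of the outgoing slopes of $u$ at $y$. On a finite connected graph, every finitely supported measure of total mass $0$ is of the form $\Delta u$. We put
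$$K_\Sigma=\sum_y\bigl(2g(y)-2+\mathrm{val}(y)\bigr)\delta_y ,$$
where $g(y)$ is the genus of the point $y$ and $\mathrm{val}(y)$ is its valence.

**2.3.** *Norms of differential forms.* Let $\|\cdot\|_y$ be the Kähler norm on $\Omega_Y$ ([Tem16]). We use two of its properties.

(2.3.1) *If $\omega$ has no zeros or poles on a neighbourhood of $y\in\Sigma$ that contains the discs attached to $y$, then $\log\|\omega\|$ is piecewise affine on $\Sigma$ near $y$, and $\Delta\log\|\omega\|=-K_\Sigma$ at $y$.*

Indeed, the slope along a branch $b$ is $-1-\mathrm{ord}_b\,\tilde\omega$, where $\tilde\omega$ is the reduction of $\omega$ to the residue curve ([BT20, Lemma 3.3.2]). The divisor of $\tilde\omega$ has degree $2g(y)-2$.

(2.3.2) *Let $D=\{|s|<1\}$ be a disc attached to $y$. If a form $\omega$, defined near $D\cup\{y\}$, equals $a(s)\,ds$ on $D$ and $a$ has no zeros, then $\|\omega\|_y=|a(0)|$.*

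**2.4. Lemma.** *Let $Z$ be a finite étale covering of the open unit disc.*

(1) *For each $N$ there is a constant $c_N$ such that, if $\deg Z\le N$, then $Z$ splits over every open subdisc of radius $e^{-c_N}$.*

(2) *If $Z$ is a torsor under an elementary abelian $p$-group, of any order, then it splits over every open subdisc of radius $e^{-c_p}$.*

(3) *If $Z$ is a torsor under an $\ell$-group with $\ell\ne p$, then it is trivial.*

*Proof.* Part (1) is due to Dwork and Robba [DR79]; see also [Lüt93, Theorem 2.1]. In (2), $Z$ is a fibre product of coverings of degree $p$, so (1) applies. Part (3) reduces to $\mu_\ell$-torsors over closed discs. These are trivial, because a unit on a closed disc is an $\ell$-th power. $\square$

## 3. The depth of a covering

**3.1.** *Sheets.* Let $f\colon Y\to X$ be a connected étale covering. Cover $X$ by finitely many connected open sets $W_i$, each with finite boundary consisting of points of type 2, such that $f^{-1}(W_i)$ is a disjoint union of finite étale coverings of $W_i$. Since $X$ is a tree, the intersections $W_i\cap W_j$ are connected.

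Choose a skeleton $\Gamma$ of $X$, not reduced to a point, whose vertex set $V$ contains $o$, the boundaries of the $W_i$, and a point of each $W_i$. Let $\tau\colon X\to\Gamma$ be the retraction. Then $W_i=\tau^{-1}(\Gamma_i)$, where $\Gamma_i=W_i\cap\Gamma$.

A *sheet* over $W_i$ is a connected component of $f^{-1}(W_i)$. Call two sheets adjacent if they meet. This makes the set of sheets a connected, locally finite graph. Let $r(Z)$ be the distance in this graph from a fixed sheet to $Z$.

Identify each component $B$ of $X-\Gamma$ with the open unit disc. The *depth* $t(Z)$ of a sheet $Z$ over $W_i$ is the infimum of the $t\ge0$ such that $Z$ splits over every open disc of radius $e^{-t}$ in every $B\subset W_i$. It is finite by Lemma 2.4 (1).

**3.2. Theorem.** *If $f$ is not an isomorphism, then there is $\varepsilon>0$ such that $t(Z)>\varepsilon\, r(Z)$ for infinitely many sheets $Z$.*

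**3.3.** The proof requires three lemmas, and first a suitable skeleton of $Y$. Start with a skeleton whose vertices include $f^{-1}(V)$. Repeatedly delete any vertex of valence one and genus zero outside $f^{-1}(V)$, together with its edge. Each component of $Y-f^{-1}(V)$ is relatively compact, so only finitely many deletions take place in it. We obtain a skeleton $\Sigma$ with the following property.

(3.3.1) *An open disc in $Y$ that misses $f^{-1}(V)$ also misses $\Sigma$.*

Each disc of $Y-\Sigma$ maps into a component of $X-V$. The image of a disc in an annulus avoids the skeleton of the annulus, so the disc maps into a component of $X-\Gamma$. In particular $f^{-1}(\Gamma)\subset\Sigma$.

Put $f^*\delta_x=\sum_{f(y)=x}n_y\delta_y$, where $n_y$ is the local degree. Along a branch at $y$, the map $f$ multiplies lengths by the degree of that branch. These degrees, taken over a fixed branch at $f(y)$, add up to $n_y$. Hence, for $u$ piecewise affine on $\Gamma$,

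(3.3.2) $\quad\Delta(u\circ\tau\circ f)=f^*\Delta u$ on $\Sigma$.

Give $\Omega_X$ the metric defined by $\|dz\|^\circ=\max(1,|z|)^2$. For $y\in\Sigma$ set
$$\varphi(y)=\log\|\omega\|^\circ_{f(y)}-\log\|f^*\omega\|_y ,$$
where $\omega$ is any non-zero rational form on $X$. The value does not depend on $\omega$.

**3.4. Lemma.** *The function $\varphi$ is continuous and piecewise affine, and $\Delta\varphi=K_\Sigma+2f^*\delta_o$.*

*Proof.* Let $y\in\Sigma$ and $x=\tau f(y)$. Choose $a\in C$ with $\tau(a)\neq x$, and take $\omega=dz/(z-a)^2$. The function
$$\log\|\omega\|^\circ=2\log\max(1,|z|)-2\log|z-a|$$
has slope $2$ along the path from $o$ to $a$, and is locally constant off this path. So, over a neighbourhood of $x$ in $\Gamma$, it equals $u\circ\tau$ with $\Delta u=2\delta_o$. Since $f$ is étale, $f^*\omega$ has no zeros or poles over this neighbourhood. Now apply (2.3.1) and (3.3.2). $\square$

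**3.5. Lemma.** *For every sheet $Z$ we have $\varphi\le t(Z)+\operatorname{diam}\Gamma$ on $\Sigma\cap Z$.*

*Proof.* By continuity it suffices to treat a point $y$ of type 2. Take a disc $D=\{|s|<1\}$ of $Y-\Sigma$ attached to $y$. It lies in $Z$ and maps into a component $B$ of $X-\Gamma$, which is attached to $x=\tau f(y)$.

Choose a coordinate $w$, affine in $z$ or in $1/z$, such that $B=\{|w|<1\}$ and the point $s=0$ maps to $w=0$. Then $\log\|dw\|^\circ$ equals the distance $d(o,x)$ on the closure of $B$. Write $w\circ f=a(s)$ on $D$. By (2.3.2),
$$\varphi(y)=d(o,x)-\log|a'(0)|.$$

Let $t>t(Z)$. Then $f$ has a section $\sigma$ over $\{|w|<e^{-t}\}$ through the point $s=0$. The image of $\sigma$ is an open disc missing $f^{-1}(V)$, so it lies in $D$ by (3.3.1). The Cauchy estimate gives $|(s\circ\sigma)'(0)|\le e^{t}$, that is, $|a'(0)|\ge e^{-t}$. $\square$

**3.6. Lemma.** *There are a continuous piecewise affine function $\tilde r\ge 0$ on $\Sigma$ and a finitely supported measure $\mu\ge\delta_o$ on $\Gamma$ such that:*

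(1) *$|\tilde r-r(Z)|\le1$ on $\Sigma\cap Z$ for every sheet $Z$;*

(2) *$\tilde r$ is proper;*

(3) *$\Delta\tilde r\le f^*\mu$.*

*Proof.* Take a piecewise affine partition of unity $(\chi_i)$ on $\Gamma$, with $\chi_i$ compactly supported in $\Gamma_i$. Let $Z_i(y)$ be the sheet over $W_i$ containing $y$, when $f(y)\in W_i$. Put
$$\tilde r(y)=\sum_i\chi_i(\tau f(y))\,r(Z_i(y)),\qquad \mu=\delta_o+\sum_i|\Delta\chi_i| .$$

The sheets containing a given point are mutually adjacent, which gives (1). It also shows that, locally on $\Sigma$,
$$\tilde r=r_0+\sum_i e_i\,\chi_i\circ\tau\circ f$$
with $r_0$ constant and $e_i\in\{0,1\}$. Hence (3) follows from (3.3.2).

Finally, only finitely many sheets satisfy a given bound on $r(Z)$, and the part of a sheet over $W_i$ lying above $\operatorname{supp}\chi_i$ is compact. This gives (2). $\square$

**3.7.** *Proof of Theorem 3.2.* By 2.1, $f$ has infinite degree. Let $m$ be the total mass of $\mu$, and put $\varepsilon=1/(2m)$. Suppose that $t(Z)\le\varepsilon r(Z)$ for all but finitely many sheets.

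Choose $h$ on $\Gamma$ with $\Delta h=2\mu/m-2\delta_o$, and set
$$\psi=\varphi+h\circ\tau\circ f-\tilde r/m .$$
By Lemmas 3.4 and 3.6,
$$\Delta\psi\ \ge\ K_\Sigma+f^*\mu/m\ \ge\ K_\Sigma+f^*\delta_o/m .\tag{3.7.1}$$
By Lemmas 3.5 and 3.6, $\psi\le\mathrm{const}-\varepsilon\tilde r$. So every set $\{\psi\ge c\}$ is compact.

Since $f$ has infinite degree, there is a compact connected subgraph $S_0\subset\Sigma$ with $f^*\delta_o(S_0)>2m$. Choose $c<\min_{S_0}\psi$, different from the values of $\psi$ at its break points and at the vertices of $\Sigma$. Let $S$ be the component of $\{\psi\ge c\}$ containing $S_0$. It is a finite connected graph.

The number $\Delta\psi(S)$ is the sum of the slopes of $\psi$ along the branches leaving $S$. These slopes are negative, so $\Delta\psi(S)\le0$. On the other hand,
$$K_\Sigma(S)\ge\sum_{y\in S}(\mathrm{val}_S(y)-2)=-2\chi(S)\ge-2,$$
where $\chi(S)$ is the Euler characteristic. Thus (3.7.1) gives $\Delta\psi(S)>0$, a contradiction. $\square$

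**3.8. Corollary.** *Every continuous homomorphism from $\Pi$ to a discrete group is trivial.*

*Proof.* Let $H$ be the image, and $Y$ the covering with fibre $H$. The sheets over $W_i$ correspond to the cosets of a finite subgroup of $H$, so they all have the same degree. By Lemma 2.4 (1) their depths are bounded. Hence $Y=X$ by Theorem 3.2. $\square$

**3.9. Corollary.** *If the local field $F$ is not a finite extension of $\mathbb Q_p$, then every continuous homomorphism $\varrho\colon\Pi\to\mathrm{GL}(n,F)$ is trivial.*

*Proof.* If $F$ is archimedean, then $\mathrm{GL}(n,F)$ has no small subgroups. So $\varrho$ has open kernel, and Corollary 3.8 applies.

Let $F$ be non-archimedean, with prime element $\varpi$. For lattices $L,L'\subset F^n$, let $\operatorname{dist}(L,L')$ be the least $m\ge0$ with $\varpi^mL\subset L'\subset\varpi^{-m}L$. This is a $\mathrm{GL}(n,F)$-invariant metric. Let $Y$ be the covering whose fibre is the $\Pi$-orbit $\mathcal L$ of the standard lattice, and choose the $W_i$ as in 3.1.

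Choose a geometric point of each $W_i$ and a path from it to $x_0$. Let $K_i\subset\mathrm{GL}(n,F)$ be the resulting image of the fundamental group of $W_i$. The sheets over $W_i$ are the $K_i$-orbits in $\mathcal L$. These orbits are finite, so $K_i$ fixes a lattice $L_i$, namely the sum of the lattices in one orbit. For a sheet $Z$ over $W_i$, put $m(Z)=\operatorname{dist}(L,L_i)$, where $L$ is any lattice in its orbit.

If $W_i\cap W_j\ne\emptyset$, join the chosen points of $W_i$ and $W_j$ by paths in $W_i$ and $W_j$ to a geometric point of the intersection. This gives a loop at $x_0$, with image $g_{ij}\in\mathrm{GL}(n,F)$. Suppose that sheets $Z$ over $W_i$ and $Z'$ over $W_j$ meet. As $W_i\cap W_j$ is connected, they meet over every point of it. So some $L$ in the orbit $Z$ has $g_{ij}L$ in the orbit $Z'$, whence
$$m(Z')\le m(Z)+\operatorname{dist}(g_{ij}L_i,L_j).$$
Therefore $m(Z)=O(r(Z)+1)$.

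Let $Z$ be a sheet over $W_i$, and $m=\max(m(Z),1)$. Then $Z$ is dominated by the Galois covering of $W_i$ whose group $H$ is the image of $K_i$ in $\mathrm{GL}(L_i/\varpi^{2m}L_i)$. Let $H_s\subset H$ be the subgroup acting trivially modulo $\varpi^s$. The order of $H/H_1$ is at most $N$, the order of $\mathrm{GL}(n)$ over the residue field of $F$. We apply Lemma 2.4 successively to the steps of a normal series of $H$.

- If the residue characteristic of $F$ is $\ell\ne p$, then $H_1$ is an $\ell$-group, and $t(Z)\le c_N$.
- Otherwise $F$ has characteristic $p$. Then each $H_s/H_{2s}$ is an elementary abelian $p$-group, and $t(Z)\le c_N+c_p\lceil\log_2 2m\rceil$.

In both cases $t(Z)=O(\log(r(Z)+2))$. By Theorem 3.2, $\Pi$ fixes the standard lattice. So $\varrho$ takes values in a profinite group, and is trivial by Corollary 3.8. $\square$

**3.10. Remark.** The hypothesis that $C$ has characteristic $0$ is essential. Over a base field of characteristic $p$, the period map of [GH94] for $\mathbb F_q((t))$ gives a non-trivial $\mathbb F_q((t))$-local system on the projective line.

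## 4. Realization of linear groups

**4.1. Definition.** A linear algebraic group $G$ over $\mathbb Q_p$ is of *isotropic type* if it is connected, equals its derived group, and has no non-trivial anisotropic semisimple quotient. We write $G(\mathbb Q_p)^+$ for the subgroup of $G(\mathbb Q_p)$ generated by its unipotent elements.

Such a group is a semidirect product $S\ltimes U$, where $U$ is unipotent and $S$ is semisimple with all $\mathbb Q_p$-simple factors isotropic.

**4.2. Theorem.** *Let $F$ be a local field and $M\ne1$ a closed subgroup of $\mathrm{GL}(n,F)$. The following are equivalent.*

(1) *$M$ is a Galois group over $X$.*

(2) *$F$ is a finite extension of $\mathbb Q_p$, and $M$ has no proper open normal subgroup.*

(3) *$F$ is a finite extension of $\mathbb Q_p$, and $M=G(\mathbb Q_p)^+$ for a $\mathbb Q_p$-subgroup $G$ of $\mathrm{GL}(n[F:\mathbb Q_p])$ of isotropic type.*

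We first treat the group theory, and then construct the local systems.

**4.3. Proposition.** *Let $M$ be a closed subgroup of $\mathrm{GL}(n,\mathbb Q_p)$ with no proper open normal subgroup, and let $G$ be its Zariski closure. Then $G$ is of isotropic type and $M=G(\mathbb Q_p)^+$.*

*Proof.* Every continuous homomorphism from $M$ to a discrete group is trivial. The same therefore holds for homomorphisms to profinite groups and to commutative $p$-adic Lie groups. Since anisotropic semisimple groups have compact groups of points, $G$ is of isotropic type. Let $\mathfrak g$ be its Lie algebra.

The Lie algebra $\mathfrak m$ of $M$ is an ideal of $\mathfrak g$, by Zariski density. The adjoint action of $M$ on $\mathfrak g/\mathfrak m$ has open kernel, so it is trivial. Hence $\mathfrak g=[\mathfrak g,\mathfrak g]\subset\mathfrak m$, and $M$ is open in $G(\mathbb Q_p)$.

For $\gamma\in M$, the valuations of the eigenvalues of $\gamma$ grade every representation of $G$, compatibly with tensor products. A positive multiple of this grading is a cocharacter $\lambda$ of $G$. Let $U_{\pm\lambda}$ be the associated unipotent subgroups, and $Z_\lambda$ the centralizer of $\lambda$. Conjugation by $\gamma^{\pm1}$ contracts $U_{\pm\lambda}(\mathbb Q_p)$ to $1$. Since $M$ is open, it contains both groups.

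The product map $U_{-\lambda}\times Z_\lambda\times U_\lambda\to G$ is an open immersion ([CGP15, Proposition 2.1.8]). As $G(\mathbb Q_p)$ is Zariski dense, the rational points of these three groups generate $G(\mathbb Q_p)$. So $U_\lambda(\mathbb Q_p)$ and $U_{-\lambda}(\mathbb Q_p)$ generate a normal subgroup of $G(\mathbb Q_p)$. Let $M_0\subset M$ be the product of these normal subgroups over all $\gamma$.

We claim that $M_0$ is open. The Lie algebras of all the $U_{\pm\lambda}$ span an ideal $\mathfrak v$, and it suffices to show that $\mathfrak v=\mathfrak g$. If not, $\mathfrak g/\mathfrak v$ has a simple quotient $\mathfrak s$. The group $M$ acts irreducibly on $\mathfrak s$, with all eigenvalues units. The trace form is non-degenerate on the span of $M$ in $\operatorname{End}(\mathfrak s)$, and it is integral on $M$. Thus the image of $M$ is bounded, hence trivial, which is absurd.

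Write $G=S\ltimes U$. By the Jacobson–Morozov theorem, every unipotent element of $S(\mathbb Q_p)$ has conjugates tending to $1$, so it lies in $M_0$.

The image of $M_0\cap U(\mathbb Q_p)$ in the vector space $E=(U/[U,U])(\mathbb Q_p)$ is an open $M$-stable subgroup. Let $E'$ be the largest subspace contained in it. Then $M$ preserves a lattice in $E/E'$, so it acts trivially there. As $G$ is perfect, $E'=E$. Since $U(\mathbb Q_p)$ is nilpotent, it follows that $U(\mathbb Q_p)\subset M_0$.

Hence $M_0=G(\mathbb Q_p)^+$. It is open and normal in $M$, so it equals $M$. $\square$

**4.4.** *Modifications of vector bundles.* Let $T=\mathrm{Spa}(R,R^+)$ be affinoid perfectoid over $C$. Let $\xi$ generate the kernel of $B_{\rm dR}^+(C)\to C$. Let $W$ be a finite-dimensional $\mathbb Q_p$-vector space and $\Lambda\subset W\otimes B_{\rm dR}(R)$ a $B^+_{\rm dR}(R)$-lattice.

Modifying $W\otimes\mathcal O$ by $\Lambda$ along the divisor given by $T$ yields a vector bundle $\mathcal E(\Lambda)$ on the relative Fargues–Fontaine curve of $T$ (cf. [SW20]). This construction is exact and commutes with tensor products and base change. The global sections of $\mathcal E(\Lambda)$ form a subset of $\Lambda$. We use the following results.

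(4.4.1) *Over a geometric point, every bundle is a direct sum of the stable bundles $\mathcal O(\lambda)$, $\lambda\in\mathbb Q$. In particular, a bundle is trivial if and only if it is semistable of degree $0$* ([FF18]).

(4.4.2) *The set of points of $T$ over which a bundle is trivial is open. Taking sections is a tensor equivalence from the bundles that are trivial over all geometric points to the pro-étale $\mathbb Q_p$-local systems on $T$* ([KL15]; see also [FS21, Theorem II.2.19, Corollary II.2.20]).

(4.4.3) *The fibre at $x_0$ identifies pro-étale $\mathbb Q_p$-local systems on $X$ with continuous $\mathbb Q_p$-representations of $\Pi$* ([dJ95, Theorem 4.2], [KL15, §§8.4, 9.1]).

(4.4.4) $H^0(X,\mathbb B^+_{\rm dR})=B^+_{\rm dR}(C)$.

The last statement follows from $H^0(X,\hat{\mathcal O})=C$ ([Sch13, Corollary 6.19]) by $\xi$-adic approximation.

**4.5.** *A family of lattices.* Let $G=S\ltimes U\ne1$ be of isotropic type. Choose a nilpotent element $N\in\operatorname{Lie}S$ with non-zero component in every $\mathbb Q_p$-simple factor. Choose $\iota\colon\mathrm{SL}(2)\to S$ whose differential sends $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ to $N$. The ideal generated by $N$ is all of $\mathfrak g$, because the quotient by it is both nilpotent and perfect.

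Fix a finite extension $K\subset C$ of $\mathbb Q_p$ of degree at least $\dim G$. It embeds canonically in $B^+_{\rm dR}(C)$.

Put $\Lambda'=B_{\rm dR}^+\xi^{-1}e_1\oplus B_{\rm dR}^+e_2$, where $e_1,e_2$ is the standard basis. To a point $z\in X(R)$, attach the preimage $\Lambda_z\subset\Lambda'$ of the line in $\Lambda'/\xi\Lambda'$ spanned by $z\xi^{-1}e_1+e_2$. On the charts with coordinates $z$ and $w=1/z$, this lattice is spanned by the columns of
$$\gamma=\begin{pmatrix}1&\tilde z\,\xi^{-1}\\0&1\end{pmatrix},\qquad\text{respectively}\qquad \gamma=\begin{pmatrix}\xi^{-1}&0\\ \tilde w&\xi\end{pmatrix}.$$
Here the tildes denote lifts to $B^+_{\rm dR}(R)$. Both matrices have determinant $1$, so $\gamma$ is well defined modulo right multiplication by $\mathrm{SL}(2,B^+_{\rm dR}(R))$.

For $g\in G(K)$ and a representation $W$ of $G$ over $\mathbb Q_p$, we obtain a family of lattices over $X$ and a family of bundles:
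$$\Lambda_g(W)=g\,\iota(\gamma)\,(W\otimes B^+_{\rm dR}),\qquad \mathcal E_g(W)=\mathcal E(\Lambda_g(W)).$$
The functor $W\mapsto\mathcal E_g(W)$ is an exact tensor functor. Since $G$ has no non-trivial characters, all these bundles have degree $0$.

**4.6. Lemma.** *There is a non-empty open subset $\Omega\subset G(K)$ such that, for all $g\in\Omega$ and all $W$, the bundle $\mathcal E_g(W)$ is trivial over every geometric point of $X$.*

*Proof.* Choose $a\in\mathrm{SL}(2,K)$ such that the line spanned by $ae_1$ is not defined over $\mathbb Q_p$. Over a geometric point, $\mathcal E(a\Lambda')$ contains $\mathcal O^2$ with colength one. So it is $\mathcal O(1/2)$ or $\mathcal O(1)\oplus\mathcal O$. In the second case, the projection to $\mathcal O$ would give a non-zero linear form over $\mathbb Q_p$ vanishing on $ae_1$. Hence it is $\mathcal O(1/2)$.

The subsheaf $\mathcal E(a\Lambda_z)$ has rank $2$, degree $0$ and slopes at most $1/2$. It is therefore trivial. (This recovers the local system of Gross and Hopkins.) Every representation of $\mathrm{SL}(2)$ is a summand of a sum of tensor powers of the standard one. So $g=\iota(a)$ has the required property.

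Let $W_0$ be a faithful representation of $G$, and $\Theta$ a compact open subgroup of $G(K)$. Choose affinoid perfectoid spaces $T_1,T_2$ that surject onto the two closed unit discs covering $X$. The bundles $\mathcal E_{\theta\iota(a)}(W_0)$, for $\theta\in\Theta$, form a single bundle for the affinoid perfectoid space $T_j\times\underline\Theta$. Its locus of triviality is open by (4.4.2), and contains $|T_j|\times\{1\}$. Since $|T_j|$ is quasi-compact, there is an open subgroup $\Theta'\subset\Theta$ such that the locus contains $|T_j|\times\Theta'$ for $j=1,2$. Put $\Omega=\Theta'\iota(a)$.

Any $W$ is a subquotient of a sum of tensor powers of $W_0$. A subbundle or quotient bundle of degree $0$ of a trivial bundle is semistable, hence trivial. This proves the lemma. $\square$

For $g\in\Omega$ we thus have a tensor functor $W\mapsto\mathbb L_g(W)$ to local systems on $X$. At $x_0$ the lattice $\Lambda_g(W)$ is $W\otimes B^+_{\rm dR}(C)$, so the fibre of $\mathbb L_g(W)$ there is $W$. By (4.4.3) and Tannaka duality, we obtain a continuous homomorphism
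$$\varrho_g\colon\Pi\longrightarrow G(\mathbb Q_p).$$

**4.7. Lemma.** *There is $g\in\Omega$ such that $N_g=\operatorname{Ad}(g)N$ lies in $\mathfrak h\otimes K$ for no proper $\mathbb Q_p$-subspace $\mathfrak h\subset\mathfrak g$.*

*Proof.* It suffices that the conjugates $\sigma(N_g)$, for $\sigma\colon K\to\overline{\mathbb Q}_p$, span $\mathfrak g\otimes\overline{\mathbb Q}_p$. The group $\operatorname{Res}_{K/\mathbb Q_p}G$ becomes $\prod_\sigma G$ over $\overline{\mathbb Q}_p$. There the condition says that the vectors $\operatorname{Ad}(g_\sigma)N$ span, and it is Zariski open.

The condition can be satisfied, because the orbit of $N$ spans the ideal generated by $N$, and there are at least $\dim G$ embeddings $\sigma$. Finally, $\Omega$ is Zariski dense in the connected group $\operatorname{Res}_{K/\mathbb Q_p}G$. $\square$

**4.8. Lemma.** *For $g$ as in Lemma 4.7, the image of $\varrho_g$ is Zariski dense in $G$.*

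*Proof.* Let $H$ be the Zariski closure of the image. By Corollary 3.8 and Proposition 4.3, $H$ has no non-trivial characters. By Chevalley's theorem, $H$ is then the stabilizer of a vector $v$ in some representation $W$ of $G$.

The vector $v$ extends to a global section of $\mathbb L_g(W)$. For large $j$ we have inclusions of sheaves
$$\mathbb L_g(W)\subset\Lambda_g(W)\subset W\otimes\xi^{-j}\,\mathbb B^+_{\rm dR}.$$
By (4.4.4) the section is constant in the last sheaf. It equals $v$, as we see at $x_0$. Thus $v$ belongs to $\Lambda_g(W)$ at every point of $X$.

At a point $z\in\mathbb Z$ this means that
$$\exp(-z\,\xi^{-1}N_g)\,v\in W\otimes B^+_{\rm dR}(C).$$
The left side is a polynomial in $z$, so each of its coefficients lies in the $\mathbb Q$-vector space on the right. In particular $N_gv$ is divisible by $\xi$. But $N_gv\in W\otimes K$, and $K$ injects into $B_{\rm dR}^+(C)/\xi$. Hence $N_gv=0$, that is, $N_g\in(\operatorname{Lie}H)\otimes K$. By the choice of $g$, we get $H=G$. $\square$

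**4.9.** *Proof of Theorem 4.2.* Corollaries 3.8 and 3.9 show that (1) implies (2). Proposition 4.3 shows that (2) implies (3).

Assume (3), and let $M'$ be the closure of the image of $\varrho_g$, with $g$ as in Lemma 4.7. It is Zariski dense in $G$ by Lemma 4.8, and has no proper open normal subgroup by Corollary 3.8. Proposition 4.3 now gives $M'=G(\mathbb Q_p)^+=M$. This proves (1). $\square$

## 5. Examples

**5.1.** *Linear groups.* Let $G$ be a simply connected, absolutely almost simple group over a non-archimedean local field $F$. If $G$ is isotropic and $F$ is $p$-adic, then $G(F)$ is generated by unipotent elements ([PR94, Theorem 7.6]). If $G$ is anisotropic, then $G(F)$ is profinite. Theorem 4.2 therefore gives:

*$G(F)$ is a Galois group over $X$ if and only if $F$ is a finite extension of $\mathbb Q_p$ and $G$ is isotropic.*

Finite products of these Galois groups also occur. So do non-reductive groups, such as $\mathrm{Sp}(2n,\mathbb Q_p)$ acting on the Heisenberg group. The groups $\mathrm{SL}(2,\mathbb Q_\ell)$ for $\ell\neq p$, and $\mathrm{SL}(2,\mathbb F_p((t)))$, do not occur.

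We turn to non-linear groups. Let $\mathcal T$ be the $d$-regular tree. The group $U(\mathrm{Alt}(d))^+$ of [BM00] consists of the type-preserving automorphisms of $\mathcal T$ whose local permutations, with respect to a legal colouring, are all even.

**5.2. Theorem.** *Let $d=mp+1$, with $m\ge2$ and $d\ge6$. There is an étale covering of $X$ by the open unit disc whose fibre is the set of vertices of one type in $\mathcal T$, and on which $\Pi$ acts by automorphisms of $\mathcal T$. The closure $M$ of the image of $\Pi$ in $\operatorname{Aut}(\mathcal T)$ has the following properties.*

(1) *$M$ is abstractly simple and contains $U(\mathrm{Alt}(d))^+$. If $p$ is odd, then $M=U(\mathrm{Alt}(d))^+$.*

(2) *$M$ has no non-trivial finite-dimensional representation over any field.*

The construction imitates the canonical subgroup of Lubin and Katz [Kat73] and the fundamental domain for Hecke correspondences on Lubin–Tate space ([GH94], [Far06]). We replace the Hecke correspondence by an explicit one with larger monodromy.

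**5.3. Lemma.** *There are $\bar b_1,\dots,\bar b_m\in k$, with $\bar b_m=1$, such that the Galois group of $\sum_{i=1}^m\bar b_ix^{ip+1}-ux+1$ over $k(u)$ contains $\mathrm{Alt}(d)$.*

*Proof.* First take $b=(b_1,\dots,b_m)$ to be indeterminates, and call the polynomial $h$. Since $xh'=h-1$, it is separable, and so are all its specializations.

The equation $h=0$ reads $u=\sum b_ix^{ip}+1/x$. This function of $x$ has two poles, of orders $d-1$ and $1$. So the Galois group over $\overline{k(b)}(u)$ is transitive, and its inertia group at $u=\infty$ has orbits of sizes $d-1$ and $1$. It is therefore doubly transitive.

Now consider the Galois group over $k(b,u)$ and its inertia group along $b_m=0$. The Newton polygon of $h$ there has a horizontal part, corresponding to $d-p$ simple roots of the reduction, and one segment of length $p$ and height $1$. So the inertia group fixes $d-p$ roots and is transitive on the other $p$. Hence it contains a $p$-cycle.

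As $p\le d-3$, Jordan's theorem shows that the group over $k(b,u)$ contains $\mathrm{Alt}(d)$. So does its non-trivial normal subgroup, the group over $\overline{k(b)}(u)$.

Equivalently, the curve of ordered $(d-2)$-tuples of distinct roots is geometrically irreducible over $k(b)$. This remains true for $b$ in a dense open subset of $k^m$. Choose such a point with $b_m\neq0$, and rescale $x$ and $u$ to get $\bar b_m=1$. $\square$

**5.4.** *A correspondence.* Let $\nu$ be the valuation with $\nu(p)=1$. Choose $\alpha\in C$ with $\alpha^d=p$, and lifts $b_i$ of the $\bar b_i$ with $b_m=1$. Put
$$P(x)=\sum_{i=1}^m b_i\,\alpha^{(m-i)p}x^{ip}.$$
Let $Y_1,Y_2$ be two copies of the open disc $\{\nu(u)>0\}$, and let $Y_0=\{0<\nu(x)<1\}$. Define $f_i\colon Y_0\to Y_i$ by
$$f_1(x)=P(x)+p/x,\qquad f_2(x)=f_1(p/x).$$

For $u\in Y_1$, all roots of the monic equation $xP(x)-ux+p=0$ lie in $Y_0$. So $f_1$ is finite of degree $d$. It is étale, because $|P'(x)|<|p|<|p/x^2|$. The same holds for $f_2$. Comparing terms gives
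$$\nu(f_1(x))\ \begin{cases}=(d-1)\nu(x)&\text{if }\nu(x)<1/d,\\ \ge1-1/d&\text{if }\nu(x)=1/d,\\ =1-\nu(x)&\text{if }\nu(x)>1/d.\end{cases}\tag{5.4.1}$$
In the last case the term $p/x$ dominates. So $f_1$ maps $\{1/d<\nu(x)<1\}$ isomorphically onto $\{0<\nu(u)<1-1/d\}$. Let $\sigma_1$ be the inverse, and put $\sigma_2=p/\sigma_1$, which is the corresponding section of $f_2$.

Let $E_i\subset Y_i$ be the closed disc $\{\nu(u)\ge1-1/d\}$. After rescaling $x$ by $\alpha$ and $u$ by $\alpha^{d-1}$, the covering $f_1$ over $E_1$ has étale reduction, given by the polynomial of Lemma 5.3. So its space of $(d-2)$-tuples is connected. Together with Lemma 2.4 (3), applied to the sign character, this gives:

(5.4.2) *The monodromy group of $f_i$ contains $\mathrm{Alt}(d)$, with equality if $p$ is odd.*

Put
$$D_i=\{\nu(u)>1/d\}\subset Y_i,\qquad A=\{1/d<\nu(x)<1-1/d\}\subset Y_0 .$$
Each $f_i$ identifies $A$ with an outer annulus of the open disc $D_i$, and the two orientations are opposite. Gluing $D_1$ and $D_2$ along $A$ gives a smooth proper curve of genus $0$. We identify this curve with $X$.

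**5.5. Lemma.** *The inclusions $D_i\subset X$ extend to étale coverings $\Phi_i\colon Y_i\to X$ with $\Phi_1f_1=\Phi_2f_2$. Over each geometric point of $X$, the fibres of $Y_1\sqcup Y_2$ and of $Y_0$ are the vertices and the edges of a $d$-regular tree.*

*Proof.* Let $\kappa_1=f_2\sigma_1$ and $\kappa_2=f_1\sigma_2$. On the image of $A$ these are the gluing maps. If $\nu(u)\le1/d$, then (5.4.1) gives
$$\nu(\kappa_i(u))\ge(d-1)\nu(u),\tag{5.5.1}$$
with equality when $\nu(u)<1/d$.

We can therefore extend $\Phi_1$ and $\Phi_2$ inductively to the discs $\{\nu(u)>d^{-1}(d-1)^{-n}\}$, for $n=1,2,\dots$, by the formulas $\Phi_1=\Phi_2\kappa_1$ and $\Phi_2=\Phi_1\kappa_2$ on $\{\nu(u)<1-1/d\}$. At each step these formulas already hold on the smaller discs, so the extensions glue. The resulting maps are étale. Every point of $Y_0$ lies in the image of $\sigma_1$ or of $\sigma_2$, so $\Phi_1f_1=\Phi_2f_2$.

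Take points with values in any complete algebraically closed extension of $C$. Form the $d$-regular graph with vertex set $Y_1\sqcup Y_2$, in which each $x\in Y_0$ is an edge joining $f_1(x)$ to $f_2(x)$. Call $u\in Y_i-D_i$ an *outer* vertex, and $\sigma_i(u)$ its *parent edge*.

By (5.4.1), every edge outside $A$ is the parent edge of exactly one outer vertex. By (5.5.1), following parent edges leads to $D_1\sqcup D_2$ in finitely many steps. The subgraph with vertices $D_1\sqcup D_2$ and edges $A$ has one component for each point of $X$, and that component is a single vertex or a single edge. Hence the components of the whole graph are trees, and their vertex sets are the fibres of $\Phi=\Phi_1\sqcup\Phi_2$.

Fix $j\in\{1,2\}$. Let $T_n$ be the space of non-backtracking paths of length $n$ starting in $D_j$. It is open and closed in an iterated fibre product of the maps $f_1,f_2$, so it is finite étale over $D_j$. The endpoint map
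$$\bigsqcup_{n\ge0}T_n\longrightarrow\Phi^{-1}(D_j)$$
is étale. It is bijective on geometric points, since each tree over a point of $D_j$ has exactly one vertex in $D_j$. So it is an isomorphism. Thus $\Phi_1$ and $\Phi_2$ are étale coverings, and so is $\Phi_1f_1$. $\square$

**5.6.** *Proof of Theorem 5.2.* By Lemma 5.5, $\Pi$ acts continuously on the tree $\mathcal T$ over $x_0$, preserving types. It is transitive on the vertices of each type, since $Y_1$ and $Y_2$ are connected.

Let $u$ be a vertex in $Y_i$. The orbits of its stabilizer on tuples of edges at $u$ correspond to the components of the fibre powers of $f_i$. So the stabilizer permutes these edges through the monodromy group of $f_i$, which is described in (5.4.2).

Next, consider the paths of length $n\ge1$ starting in $E_j$. By (5.4.1) and (5.5.1), the endpoint map identifies $T_n|_{E_j}$ with the circle
$$\{\nu(u)=d^{-1}(d-1)^{1-n}\}$$
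in $Y_1$ or $Y_2$, according to the parity of $n$. This circle is connected. Hence the stabilizer of any vertex is transitive on every sphere about that vertex. As $M$ is closed, it is doubly transitive on the ends of $\mathcal T$ ([BM00, Lemma 3.1.1]).

Radu [Rad17, Theorems A, B, F] proves the following for $d\ge6$. Let $M$ be a closed type-preserving subgroup of $\operatorname{Aut}(\mathcal T)$ that is doubly transitive on ends and whose local actions contain $\mathrm{Alt}(d)$. Then $M$ has an open normal subgroup of index at most $4$ that is abstractly simple and contains a conjugate of $U(\mathrm{Alt}(d))^+$. If the local actions equal $\mathrm{Alt}(d)$, then $M$ is a conjugate of $U(\mathrm{Alt}(d))^+$.

By Corollary 3.8, our $M$ has no proper open normal subgroup. This proves (1).

Finally, by acting independently on disjoint half-trees, we find subgroups $(\mathbb Z/2)^n$ and $(\mathbb Z/3)^n$ of $U(\mathrm{Alt}(d))^+$ for every $n$. So $M$ has no faithful finite-dimensional representation over any field. Since $M$ is simple, (2) follows. $\square$

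## References

[ALY23] P. Achinger, M. Lara, A. Youcis, *Geometric arcs and fundamental groups of rigid spaces*, J. reine angew. Math. 799 (2023).

[BM00] M. Burger, S. Mozes, *Groups acting on trees: from local to global structure*, Publ. Math. IHÉS 92 (2000).

[BT20] U. Brezner, M. Temkin, *Lifting problem for minimally wild covers of Berkovich curves*, J. Algebraic Geom. 29 (2020).

[CGP15] B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive groups*, 2nd ed., Cambridge Univ. Press, 2015.

[CTT16] A. Cohen, M. Temkin, D. Trushin, *Morphisms of Berkovich curves and the different function*, Adv. Math. 303 (2016).

[dJ95] A. J. de Jong, *Étale fundamental groups of non-Archimedean analytic spaces*, Compositio Math. 97 (1995).

[DR79] B. Dwork, P. Robba, *On natural radii of $p$-adic convergence*, Trans. Amer. Math. Soc. 256 (1979).

[Duc] A. Ducros, *La structure des courbes analytiques*, book manuscript.

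[Far06] L. Fargues, *L'isomorphisme entre les tours de Lubin-Tate et de Drinfeld: décomposition cellulaire de la tour de Lubin-Tate*, arXiv:math/0603618.

[FF18] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[FS21] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GH94] B. Gross, M. Hopkins, *Equivariant vector bundles on the Lubin–Tate moduli space*, Contemp. Math. 158 (1994).

[How25a] S. Howe, *The de Jong fundamental group of $\mathbb P^1_C$ depends on $C$ and is not always topologically countably generated*, arXiv:2512.09651.

[How25b] S. Howe, *The de Jong fundamental group of a non-trivial abelian variety is non-abelian*, arXiv:2512.09661.

[Hub01] R. Huber, *Swan representations associated with rigid analytic curves*, J. reine angew. Math. 537 (2001).

[Kat73] N. Katz, *$p$-adic properties of modular schemes and modular forms*, Lecture Notes in Math. 350, Springer, 1973.

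[KL15] K. Kedlaya, R. Liu, *Relative $p$-adic Hodge theory: foundations*, Astérisque 371 (2015).

[Lüt93] W. Lütkebohmert, *Riemann's existence problem for a $p$-adic field*, Invent. Math. 111 (1993).

[PR94] V. Platonov, A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

[Rad17] N. Radu, *A classification theorem for boundary 2-transitive automorphism groups of trees*, Invent. Math. 209 (2017).

[Ram05] L. Ramero, *Local monodromy in non-Archimedean analytic geometry*, Publ. Math. IHÉS 102 (2005).

[Ray94] M. Raynaud, *Revêtements de la droite affine en caractéristique $p>0$ et conjecture d'Abhyankar*, Invent. Math. 116 (1994).

[RZ96] M. Rapoport, Th. Zink, *Period spaces for $p$-divisible groups*, Ann. of Math. Studies 141, 1996.

[Sch13] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

[SW20] P. Scholze, J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Ann. of Math. Studies 207, 2020.

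[Tem16] M. Temkin, *Metrization of differential pluriforms on Berkovich analytic spaces*, in: Nonarchimedean and tropical geometry, Springer, 2016.
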